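# A Bose glass in the five-beam optical quasicrystal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider repulsive lattice bosons at zero temperature in the potential of five coplanar laser beams near the Penrose geometry. For small hopping, and for most beam angles and chemical potentials, we prove that the exact ground state is a Bose glass. Its correlations decay exponentially, its superfluid stiffness vanishes, and it is compressible and gapless. The theorem holds in every dimension, for every non-constant analytic quasiperiodic potential with any number of frequencies. The main step is a bound on the number of low-lying many-body levels, which makes Bourgain's semi-algebraic method available at positive density.

## Introduction

Quasicrystals, first seen in a metallic alloy [1], are ordered without being periodic. Interfering lasers impose the same kind of order on cold atoms [2], and five coplanar beams at equal angles give a potential with the symmetry of the Penrose tiling. Such a lattice can now be operated with control of all its phases [3].

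Repulsive bosons in an irregular potential are expected to form a Bose glass [4,5], an insulator that is compressible and gapless. Cetoli and Lundh [6] looked for this phase in the five-beam potential. They solved the Bogoliubov equations numerically for a trapped cloud, saw the correlations shorten and the normal fraction grow, and extrapolated to a transition. Monte Carlo studies have since found the glass in other two-dimensional quasiperiodic potentials [7–9], and it has been observed in the eightfold lattice [10,11].

Much less has been proved. A single particle is localized in any strong, non-constant analytic quasiperiodic potential, for most frequencies [12–14]. At positive density, ground-state localization is known for weakly interacting fermions on a chain [15]. We know of no published proof of a Bose glass in a two-dimensional quasiperiodic potential.

Here we give such a proof for the Bose–Hubbard model. The difficulty is to show that resonant regions cannot link up. For one particle, Bourgain [13] does this by describing the resonant parameters with polynomials of moderate degree. For a gas, the dimension of the Hilbert space is exponential in the volume, and the corresponding degree is far too large. We show that few many-body levels take part in a resonance, which reduces the degree enough.

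The rest is a multiscale analysis in the manner of [16]. Its resolvent identity is replaced by a Simon–Lieb inequality [17], which Heeney, Lis, Ryan and Ueltschi [18] recently proved for the spin-½ XY model by switching arguments. We derive the soft-core version that we need.

## Penrose potential

Five coplanar beams with equal intensity, wavelength and polarization produce

$$V(\mathbf r)=V_0\Big|\sum_{j=0}^4e^{i(\mathbf k_j\cdot\mathbf r+\vartheta_j)}\Big|^2 .\tag{1}$$

We put the bosons on a square lattice in this potential. More generally, for finite $\Lambda\subset\mathbb Z^d$, let

$$H_\Lambda=-t\sum_{\langle xy\rangle\subset\Lambda}(a_x^\dagger a_y+a_y^\dagger a_x)+\sum_{x\in\Lambda}\Big[\frac U2n_x(n_x-1)+f(\theta+\alpha x)\,n_x\Big].\tag{2}$$

Here $U>0$, $0<t<1$, $f$ is real-analytic and non-constant on $\mathbb T^\nu=\mathbb R^\nu/\mathbb Z^\nu$, and $\alpha$ is a $\nu\times d$ matrix. The potential (1) corresponds to $d=2$, $\nu=4$ and

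$$f(\theta)=V_0\Big|1+\sum_{j=1}^4e^{2\pi i\theta_j}\Big|^2,\qquad(\alpha x)_j=\frac{(\mathbf k_j-\mathbf k_0)\cdot x}{2\pi}.$$

We let $\alpha$ be a rational function, without poles, of parameters $\varphi$ in a closed cube $\Phi$, and assume that

$$\varphi\mapsto\alpha(\varphi)\xi\ \text{ has rank }\nu\text{ everywhere, for each }\xi\in\mathbb R^d\setminus\{0\}.\tag{3}$$

This holds when all entries of $\alpha$ are free. It also holds for (1) when only the five angles vary. Let $\varphi_j$ be the tangent of half the deviation of the $j$th angle from $2\pi j/5$, and take $\Phi$ around the origin so small that no two beams are collinear. The derivative of $\alpha\xi$ in the angles has rows $c_je_j-c_0e_0$, where $c_j=\mathbf k_j^\perp\cdot\xi/2\pi$. At most one $c_j$ vanishes, so the four rows are independent.

A *box* is a product of integer intervals, $|x|$ is the maximum norm on $\mathbb Z^d$, and $Q_r(x)=\{y:|y-x|\le r\}$. Let $E_N$ be the lowest $N$-particle energy and call $g_N=E_{N+1}-E_N$ the *addition energies*. Expectations refer to the ground state of $H_\Lambda-\mu N$, with the fewest particles in case of a tie. Its particle number is $N_\Lambda(\mu)$.

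Let $\rho(\mu)$ be the density in the thermodynamic limit and $\kappa=d\rho/d\mu$. At $t=0$ the compressibility is

$$\kappa_0(\mu)=\frac d{d\mu}\sum_{N\ge0}\operatorname{mes}\{\theta:f(\theta)+UN<\mu\}.$$

Since $f$ has finitely many critical values, $\kappa_0>0$ almost everywhere on $\bigcup_N[\min f+UN,\max f+UN]$. For (1) with $U\le25V_0$ this union is the whole half-line $\mu\ge0$.

To define the stiffness, close $\{1,\dots,L\}^d$ periodically in the first direction and put a phase $\vartheta$ on the closing bonds. Then $\Upsilon_L=L^{2-d}\,\partial_\vartheta^2E_N|_{\vartheta=0}$, with $N$ the ground-state particle number.

**Theorem.** *Fix $f$, $U$, the family $\alpha(\varphi)$ and a compact interval $I$. There is $c>0$ such that for all small $t$ there is a set $\mathcal G\subset\Omega=\Phi\times I$, with $\operatorname{mes}(\Omega\setminus\mathcal G)\le t^c$, having the following properties.*

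*(i) For $(\varphi,\mu)\in\mathcal G$, almost every $\theta$, and all boxes $\Lambda\ni x,y$,*
$$0\le\langle a_x^\dagger a_y\rangle_\Lambda\le C_{x,\theta}\,t^{|x-y|/8}.$$
*The average over $\theta$ decays faster than any power of $|x-y|$, uniformly in $\Lambda$.*

*(ii) For $(\varphi,\mu)\in\mathcal G$ and almost every $\theta$, $|\Upsilon_L|\le e^{-cL}$ for all large $L$.*

*(iii) $\int_\Omega(\kappa_0-\kappa)_+\,d\varphi\,d\mu\to0$ as $t\to0$. For almost every $\varphi$, wherever $\kappa>0$, every neighbourhood of $\mu$ contains a number of addition energies proportional to the volume.*

Thus, if $\kappa_0>0$ almost everywhere on $I$, the Bose glass fills a fraction of $\Omega$ that tends to one as $t\to0$.

Below, $\omega=(\varphi,\mu)$. Constants $C,c$ depend only on the fixed data, and all estimates are made for $\mu$ in a fixed neighbourhood of $I$.

## World-line approach

Let $\mathcal H$ be $H_\Lambda-\mu N$ minus its lowest eigenvalue. From $\langle a_x^\dagger[\mathcal H,a_x]\rangle\ge0$ we get

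$$U\langle n_x(n_x-1)\rangle\le(\mu-f(\theta+\alpha x))\langle n_x\rangle+t\sum_{y\sim x}\langle a_x^\dagger a_y\rangle .$$

At the site of largest density this gives $\langle n_x\rangle\le C$, so the same bound holds at every site.

Cutting bonds therefore costs at most $C$ per bond, and the $\theta$-averaged energy per site converges along cubes. The limit is concave in $\mu$, and $\rho$ is minus its derivative. By (3), for almost every $\varphi$ the shifts by each finite-index sublattice are uniquely ergodic. The same limit then holds for every $\theta$, and $N_\Lambda/|\Lambda|\to\rho$ at continuity points of $\rho$.

Let $\gamma_\Lambda$ be the distance from $\mu$ to the addition energies, and define

$$G_\Lambda(x,y;\tau)=\langle T\,a_x(\tau)a_y^\dagger(0)\rangle,\qquad\chi_\Lambda(x,y)=\int_{-\infty}^\infty G_\Lambda(x,y;\tau)\,d\tau,$$

where $\tau$ is imaginary time and $\tau=0$ means $0^-$. Both functions are symmetric in $x,y$. The Perron–Frobenius theorem and the density bound give

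$$0\le G_\Lambda\le Ce^{-\gamma_\Lambda|\tau|},\qquad\chi_\Lambda\le C/\gamma_\Lambda.\tag{4}$$

We represent each site by $K$ hard-core sites, in the spirit of Griffiths' treatment of higher spins [19]. Give each copy of $x$ the energy $f(\theta+\alpha x)+U(K-1)/2$. Let the hopping be $U/2$ between copies of one site, and $t/K$ between copies of neighbouring sites. Call this Hamiltonian $H^K$.

On states symmetric in the copies, $H^K$ equals (2) with $a_x$ replaced by $K^{-1/2}\sum_ia_{x,i}$, whose matrix elements are $\sqrt{n(K-n+1)/K}$. For $N\le K$ particles the two Hamiltonians differ in norm by at most

$$C|\Lambda|N^2/K.\tag{5}$$

The ground state of each particle sector is symmetric, by Perron–Frobenius, and has energy at least $UN^2/(2|\Lambda|)-CN$. Hence the $E_N$ and, when $\gamma_\Lambda>0$, the ground-state correlations converge as $K\to\infty$.

Expanding $e^{-\beta H^K}$ in the hopping gives world lines with positive weights. Take two replicas and mark the space-time points where their occupations differ. Each jump or operator insertion, in either replica, begins or ends a marked segment on every site it touches. Joining segments across the jumps gives disjoint paths, which we call *strands*.

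To *switch* a strand is to exchange the two occupations along it and hand its jumps and insertions to the other replica. This gives an allowed pair with the same strands. The total weight is also unchanged, since it depends only on the jumps and on the sum of the occupations.

**Lemma 1.** *Let $\Lambda$ be a box or a cylinder as above.*

*(a) $g_N$ is non-decreasing in $N$.*

*(b) Let $R\subset\Lambda$ be a box containing $x$, with $\gamma_R,\gamma_\Lambda>0$, and set $G_R=0$ if $y\notin R$. Then*
$$|G_\Lambda-G_R|(x,y;\tau)\le t\sum_{\substack{u\in R,\ v\in\Lambda\setminus R\\u\sim v}}\int G_R(x,u;\tau-\sigma)\,G_\Lambda(v,y;\sigma)\,d\sigma .$$

*(c) If $\gamma_\Lambda>0$, then for bonds $uv$ and $u'v'$,*
$$\big|\langle T(a_u^\dagger a_v)(\tau)(a_{u'}^\dagger a_{v'})(0)\rangle-\langle a_u^\dagger a_v\rangle\langle a_{u'}^\dagger a_{v'}\rangle\big|\le G_\Lambda(v,u';\tau)\,G_\Lambda(v',u;-\tau).$$

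*Proof.* We work with $H^K$ at finite $\beta$. At the end we sum over copies and let $\beta\to\infty$, then $K\to\infty$. The gaps give exponential bounds that justify these limits.

(a) Fix the occupations at times $0$ and $\beta$, and call a strand *crossing* if it joins these two times. If a strand has both ends at time $0$, replica 1 is occupied at exactly one end, because switching it cannot change the particle numbers read at time $\beta$.

A pair with $N+1$ and $N-1$ particles therefore has a crossing strand on which replica 1 is occupied at time $0$. Switching it gives a pair with $N$ and $N$ particles. The multiplicity of this map is bounded independently of $\beta$, so $E_{N+1}+E_{N-1}\ge2E_N$.

(b) Use periodic time, with replica 1 in $\Lambda$ and replica 2 in $R$. Draw strands only inside $R$, and regard a jump across its boundary as two insertions multiplied by the hopping amplitude.

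Put $a_x$ and $a_y^\dagger$ in replica 1 and switch the strand that starts at $a_x$. If it ends at $a_y^\dagger$, the new pair contributes to $G_R$. Otherwise it ends at the inner half of a boundary jump. Number conservation in replica 2 forces that half to be $a_u^\dagger(\sigma)$, and replica 1 keeps $a_v(\sigma)$ and $a_y^\dagger$. Switching again recovers the original pair, so the map is injective. This bounds $G_\Lambda-G_R$.

For the other sign, put both insertions in replica 2 and switch the strand that starts at $a_y^\dagger$.

(c) Put all four insertions in one replica. The strand from $a_v$ ends at $a_u^\dagger$ or at $a_{u'}^\dagger$, and switching it gives the upper bound. Next put one bond operator in each replica. The strand from $a_v$ now ends at $a_u^\dagger$ or at $a_{v'}$, and switching it gives the lower bound. ∎

By (a), $N_\Lambda(\mu)=\#\{N:g_N<\mu\}$. In particular, at most $C|\Lambda|$ addition energies are relevant.

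For $R=\Lambda\cap Q_r(x)$ put $s=2dt\sum_{u\in R,\,|u-x|=r}\chi_R(x,u)$. Then (b) gives

$$|\langle n_x\rangle_\Lambda-\langle n_x\rangle_R|\le Cs,\tag{6}$$

$$\chi_\Lambda(x,y)\le s\max_{|v-x|=r+1}\chi_\Lambda(v,y)\qquad(y\notin R).\tag{7}$$

Inequality (7) also holds with $\sup_\tau G_\Lambda$ in place of $\chi_\Lambda$. Inequality (6) extends to $\gamma_\Lambda=0$ by left continuity in $\mu$.

## Elementary excitations

We now show that a box with few addition energies near $\mu$ has few low-lying levels.

**Lemma 2.** *Let $0<\eta<1$, $m\ge1$ and $M\le C|\Lambda|$, and let $L=|\Lambda|/\eta$ be large. Suppose that*
$$E_{M+k}+E_{M-k}-2E_M\ge\eta\qquad(m<k\le M).$$
*Then $H_\Lambda$ has at most $L^{Cm}$ eigenvalues with $M$ particles within $L^{-3}$ of $E_M$.*

*Proof.* Take $K=\lceil L^7\rceil$, $J=K|\Lambda|$ and $\beta=L^3$. By (5), the errors in the relevant eigenvalues are $O(L^{-4})$, so $H^K$ satisfies the hypothesis with $\eta/2$. Let $\Gamma=e^{-\beta(H^K-E_M^K)}$ in the $M$-particle sector and $z=\operatorname{Tr}\Gamma$. Then

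$$z^2=\sum_{S,S'}\Gamma(S,S)\,\Gamma(S',S'),$$

where $S,S'$ are sets of occupied hard-core sites.

The two replicas have equal particle numbers. Each pair of configurations therefore has $2k$ crossing strands for some $k$, and replica 1 is occupied at time $0$ on exactly $k$ of them.

Suppose $k\le m$. Let $X$ be the set of initial sites of the crossing strands, and switch every strand with both ends at time $0$. The initial occupations become $S'\triangle X$ and $S\triangle X$, while the final ones are unchanged. For given $X$ the map is injective. By Cauchy–Schwarz, these pairs contribute at most

$$\sum_{|X|\le2m}\ \sum_{S,S'}\Gamma(S'\triangle X,S)\,\Gamma(S\triangle X,S')\le(J+1)^{2m}\operatorname{Tr}\Gamma^2\le(J+1)^{2m}z.$$

Suppose $k>m$. Switch the $k$ crossing strands on which replica 1 is initially occupied. The new pair has $M-k$ and $M+k$ particles, and the map is injective for given $S,S'$. There are at most $J^{6M}$ choices of old and new boundary values, and each matrix element of $e^{-\beta H^K}$ with $N$ particles is at most $e^{-\beta E_N^K}$. These pairs thus contribute at most $MJ^{6M}e^{-\beta\eta/2}\le1$.

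Hence $z\le(J+1)^{2m}+1$. Finally, $H^K$ has at most $e^2z$ levels within $2L^{-3}$ of $E_M^K$, and (5) transfers the count to $H_\Lambda$. ∎

A set is *semi-algebraic of complexity $B$* if it is a Boolean combination of sign conditions on at most $B$ polynomials of degree at most $B$. A map has the complexity of its graph. We use three standard facts, for bounded sets in fixed dimension and $B\ge2$.

- **F1.** Projections, and hence all fixed first-order constructions, raise the complexity to at most $B^C$ [20]. In particular, a map of complexity $B^C$ selects a point from each non-empty fibre: choose the coordinates successively, each as the midpoint of the first component of its available values.
- **F2.** A map $u$ of complexity $B$ is differentiable almost everywhere. On each coordinate line its components are continuous and monotone on at most $B^C$ pieces. Thus $\int|Du|\le B^C\sup|u|$.
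- **F3.** The $\varepsilon$-neighbourhood of the zero set of a non-zero polynomial of degree $B$ has measure at most $B^C\varepsilon$ [21].

Fix an integer $A\ge2d+8$. For a large integer $D$ put

$$r=D^A,\qquad\delta=e^{-\sqrt r},\qquad\eta=e^{-D}.$$

Call $(\omega,\theta)$ *$D$-resonant* if some box $R$ with $0\in R\subset Q_r(0)$ has $\gamma_R<\delta$ and has at most $D^{d+1}$ addition energies in $[\mu-\eta,\mu+\eta)$.

**Lemma 3.** *There is a semi-algebraic set $Y$, of complexity at most $\exp(D^{d+3})$ and measure at most $\delta^{1/2}$, which contains all $D$-resonant points and their shifts in $\mu$ by at most $\delta$.*

*Proof.* Write $p=(\varphi,\theta)$ and fix $R$ and $N$. Consider a resonant point $p_0$ of $R$ with $|g_N-\mu|<\delta$.

For $M=N,N+1$ and $k>D^{d+1}$, monotonicity of the addition energies gives

$$E_{M+k}+E_{M-k}-2E_M\ge g_{M+k-1}-g_{M-k}\ge\eta/2 .$$

Indeed, this range of indices includes $N$ and is too long to stay in the window. By Lemma 2, each of the two sectors has at most $\mathcal N=\exp(CD^{d+2})$ levels within $e^{-6D}$ of its bottom. Each therefore has a spectral gap of width at least $e^{-6D}/\mathcal N$ with at most $\mathcal N$ levels below it.

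In these sectors $H_R$ is holomorphic within distance $c/r$ of real $p$, with norm and derivatives at most $r^C$. The Riesz projections below the two gaps are thus holomorphic on a polydisc about $p_0$ of radius $\sigma=\exp(-C'D^{d+2})$. Using the eigenvalues $e_i$ below the gaps, form

$$\Pi(p,z)=\prod_{i,j}\big(z-e_i^{(N+1)}(p)+e_j^{(N)}(p)\big).$$

This polynomial is monic in $z$, of degree $l\le\mathcal N^2$, with holomorphic coefficients bounded by $r^{Cl}$. For real $p$ it vanishes at $z=g_N(p)$.

Truncate the Taylor series of the coefficients at order $lr$. On the polydisc of radius $\sigma/2$, the truncated polynomial has modulus at most $\delta^l$ at $g_N(p)$. Being monic, it has a complex root within $\delta$ of $g_N(p)$.

Now cover the $p$-space by cubes of side $\sigma/2$. For each $R$, each $N$ and each cube containing such a $p_0$, include in $Y$ all $(p,\mu)$ with $p$ in the cube and $\mu$ within $3\delta$ of a root of the truncated polynomial. By F1 the complexity is $\exp(O(D^{d+2}))$. Integrating over $\mu$ first, the measure is at most $\delta\exp(O(D^{d+2}))\le\delta^{1/2}$. ∎

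## Beam angles

For most angles, resonances cannot occur at too many different distances from a point. The argument follows Bourgain's elimination scheme [13,14]. We give a direct proof because our family $\alpha(\varphi)$ is not linear. Put $W_x(\omega)=\alpha(\varphi)x\bmod1$ and $q=\nu+1$.

**Lemma 4.** *Let $S\subset\Omega\times[0,1]^\nu$ have complexity $B$, and suppose no fibre $S_\omega$ contains a ball of radius $\varepsilon\le1$. Then, for $2\le X\le X'$,*
$$\operatorname{mes}\{\omega:W_x(\omega)\in S_\omega\text{ for some }X\le|x|\le X'\}\le B^C/X+(BX')^C\varepsilon.$$

*Proof.* Let $P(\omega,w)$ be the product of the non-zero polynomials defining $S$. Every point of $S_\omega$ is within $\varepsilon$ of a zero of $P(\omega,\cdot)$, since otherwise $S_\omega$ would contain a ball.

At each zero of $P$, one of its at most $B^C$ partial derivatives, of order zero or higher, vanishes with non-zero gradient. Fix such a derivative $\tilde P$ and let

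$$Z=\{\tilde P=0,\ \nabla\tilde P\ne0\}\cap(\Omega\times[-1,2]^\nu).$$

By (3) and compactness, $|v^{\mathsf T}DW_x|\ge c_1|x||v|$ for all $v$.

Let $\Omega'$ be the projection of the part of $Z$ where $|\nabla_\omega\tilde P|\ge\frac12c_1X|\nabla_w\tilde P|$. Select a point $w(\omega)$ of that part by F1. Differentiating $\tilde P(\omega,w(\omega))=0$ gives $|Dw|\ge c_1X/2$ almost everywhere on $\Omega'$. By F2, $\operatorname{mes}\Omega'\le B^C/X$.

Now fix $x$. On the set of $\omega\notin\Omega'$ for which it is possible, select $u(\omega)$ with $|u|\le\varepsilon$ and $(\omega,W_x+u)\in Z$. Differentiation gives

$$\nabla_\omega\tilde P+\nabla_w\tilde P\,(DW_x+Du)=0,$$

so $|Du|\ge c_1X/2$ almost everywhere on this set. The map $u$ has complexity at most $(BX')^C$, so by F2 the set has measure at most $(BX')^C\varepsilon$. Summing over $x$ and $\tilde P$ finishes the proof. ∎

**Lemma 5.** *For every sufficiently large $A$ there is $C_A$ with the following property. Let $Y\subset\Omega\times\mathbb T^\nu$ have complexity at most $B$ and measure at most $B^{-C_A}$, with $B$ large. Put $X_i=B^{A^{2i}}$. Then, outside a set of $\omega$ of measure $1/B$, for every $\theta$ at least one of the annuli*
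$$X_i\le|x|\le2X_i^A,\qquad i=1,\dots,q,$$
*contains no $x$ with $\theta+\alpha x\in Y_\omega$.*

*Proof.* Put $X_0'=B$ and $X_i'=2X_i^A$. Let $\varepsilon$ be a large negative power of $X_q'$, and let $\varepsilon'=\varepsilon^{q\nu+1}$.

Discard the $\omega$ for which $Y_\omega$ contains a ball of radius $\varepsilon'$. They have measure at most $C\varepsilon'^{-\nu}\operatorname{mes}Y$. For almost every remaining $\omega$, the set $Y_\omega$ lies within $\varepsilon'$ of the zeros of a non-zero polynomial of degree at most $B^2$. By F3 its $\varepsilon'$-neighbourhood has measure at most $B^C\varepsilon'$.

Let $\mathcal A_q$ consist of the $(\omega,w_1,\dots,w_q)$, with $\omega$ not discarded, such that $\theta+w_i\in Y_\omega$ for some $\theta$ and all $i$. Moving $\theta$ to an $\varepsilon'$-net gives

$$\operatorname{mes}\mathcal A_q\le C\varepsilon'^{-\nu}(B^C\varepsilon')^q\le B^C\varepsilon'.$$

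Recursively, let $\mathcal A_{i-1}$ consist of the $(\omega,w_1,\dots,w_{i-1})$ over which the fibre of $\mathcal A_i$ contains a ball of radius $\varepsilon$. All these sets have complexity $B^C$. Each step multiplies the measure by at most $C\varepsilon^{-\nu}$, so $\operatorname{mes}\mathcal A_0\le B^C\varepsilon$. Discard $\mathcal A_0$ too.

Suppose that, for some $\theta$, every annulus contains a point $x_i$ with $\theta+\alpha x_i\in Y_\omega$. Then there is a first $i\ge1$ with $(\omega,W_{x_1},\dots,W_{x_i})\in\mathcal A_i$. For fixed $x_1,\dots,x_{i-1}$, apply Lemma 4 to

$$\{(\omega,w):(\omega,W_{x_1},\dots,W_{x_{i-1}})\notin\mathcal A_{i-1},\ (\omega,W_{x_1},\dots,W_{x_{i-1}},w)\in\mathcal A_i\}.$$

This set has complexity at most $(X_{i-1}')^C$. Summing over $x_1,\dots,x_{i-1}$ and over $i$, the remaining exceptional $\omega$ have measure at most

$$\sum_{i=1}^q\big[(X_{i-1}')^C/X_i+(X_q')^C\varepsilon\big],$$

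with $C$ independent of $A$. Since $X_i\ge(X_{i-1}'/2)^A$, the total excluded measure is at most $1/B$ once we choose $A$, then $\varepsilon$, then $C_A$. ∎

## Correlation function

Fix $A$ as required by Lemmas 3 and 5. Which annulus is empty depends on the position, so each kind of resonance gives rise to $q$ new kinds. We number them in order of size.

Start from $B_0=\lceil t^{-c_0}\rceil$ and $\delta_0=t^{1/2}$. For $k\ge0$, $1\le i\le q$ and $j\ge1$, define

$$D_{qk+i}=B_k^{A^{2i}},\qquad r_j=D_j^A,\qquad\delta_j=e^{-\sqrt{r_j}},\qquad B_j=\lceil\exp(D_j^{d+3})\rceil .$$

Put $b_0=0$ and $b_k=2r_{qk}$ for $k\ge1$. For any fixed $\zeta>0$, choosing $c_0$ and then $t$ small gives

$$D_{j+1}\ge D_j^{A^2},\qquad b_{k+1}\le\delta_k^{-\zeta}\quad(k\ge0).\tag{8}$$

For $k\ge1$ the second bound holds because $\log b_{k+1}=O(D_k^{d+3})$, whereas $\log(1/\delta_k)=D_k^{A/2}$. We take $\zeta$ so small that all fixed powers of $b_{k+1}$ below are absorbed.

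A site $x$ has *type $0$* if $|f(\theta+\alpha x)+UN-\mu|<\delta_0$ for some $N\ge0$. It has *type $j\ge1$* if $(\omega,\theta+\alpha x)$ is $D_j$-resonant.

For $j\ge1$, let $Y_j$ be the set from Lemma 3. For $j=0$, approximate $f$ to accuracy $\delta_0$ by piecewise polynomials of degree $O(\log(1/t))$. This gives a set $Y_0$ with the same properties: complexity at most $B_0$ and measure at most $\delta_0^{1/2}$.

Let $\mathcal G$ consist of the $\omega$ such that, for every $j\ge0$, the conclusion of Lemma 5 holds for $Y_j$ with $B=B_j$, and $\operatorname{mes}(Y_j)_\omega\le\delta_j^{1/4}$. Then

$$\operatorname{mes}(\Omega\setminus\mathcal G)\le\sum_j(B_j^{-1}+\delta_j^{1/4})\le t^c.$$

For $\omega\in\mathcal G$, type $j$ is *sparse* in the following sense. For every $\theta$ and every site $x$, one of the annuli $D_{qj+i}\le|y-x|\le2r_{qj+i}$ contains no site of type $j$. This remains true when $\mu$ is shifted by at most $\delta_j$.

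Call $x$ *$k$-regular* if no site within distance $b_k$ of $x$ has a type in $[k,qk]$.

**Lemma 6.** *Suppose that all types below $k$ are sparse and that $x$ is $k$-regular. Then there is a radius $r$ such that every box $R$ with $x\in R\subset Q_r(x)$ satisfies*
$$\gamma_R\ge\delta_{qk},\qquad s\le\tfrac12e^{-\lambda_k(r+1)}\le\delta_k^{1/2},\qquad\lambda_k\ge\tfrac14\log(1/t).$$
*Here $r=0$ if $k=0$. Otherwise $r=r_j$ for some $j$ with $q(k-1)<j\le qk$.*

*Proof.* For $k=0$, (4) gives $s\le Ct^{1/2}$, and we take $\lambda_0=\frac13\log(1/t)$. For $k\ge1$, the comparison with $\delta_k^{1/2}$ follows from $j\ge k$.

Assume the statement for $k$ and let $x$ be $(k+1)$-regular. Choose $j\in(qk,qk+q]$ so that the annulus $D_j\le|y-x|\le2r_j$ contains no site of type $k$. Since $b_k\le D_j$, every $y$ with $2D_j\le|y-x|\le r_j$ is $k$-regular. Fix a box $R$ with $x\in R\subset Q_{r_j}(x)$.

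We first count the addition energies of $R$ near $\mu$. Put $\eta=e^{-D_j}$, so that $\eta\le\delta_{qk}^4$. For a $k$-regular $y\in R$ with radius $r(y)$, the box $R\cap Q_{r(y)}(y)$ has the same ground state at $\mu$ and at $\mu\pm\eta$. Shifting $\mu$ multiplies its $G$ by $e^{\pm\eta\tau}$, so by (4) its $\chi$ changes by at most $C\eta/\delta_{qk}^2$. Thus $s\le2\delta_k^{1/2}$ at $\mu\pm\eta$.

By (6), $\langle n_y\rangle_R$ differs by at most $C\delta_k^{1/2}$ between $\mu-\eta$ and $\mu+\eta$. Summing over $y$ and using (8),

$$N_R(\mu+\eta)-N_R(\mu-\eta)\le CD_j^d+Cb_{k+1}^d\delta_k^{1/2}\le D_j^{d+1}.$$

Since $x$ does not have type $j$, it follows that $\gamma_R\ge\delta_j\ge\delta_{q(k+1)}$.

Next consider the maximum of $\chi_R(y,x)e^{\lambda_k|y-x|}$ over $y\in R$. If it were attained at $|y-x|\ge2D_j$, then (7) would bound it by half of itself. It is therefore attained closer to $x$, and (4) gives

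$$\chi_R(u,x)\le C\delta_j^{-1}e^{-\lambda_k(r_j-2D_j)}\qquad(|u-x|=r_j).$$

This proves the bound on $s$ with $\lambda_{k+1}=\lambda_k(1-3r_{qk+1}^{-1/2})$. For small $t$ the product of these factors exceeds $3/4$. ∎

*Proof of (i).* Fix $\omega\in\mathcal G$. The set of $\theta$ for which some site of $Q_{b_{k+1}^2}(0)$ fails to be $k$-regular has measure at most

$$Cb_{k+1}^{2d}\sum_{j\ge k}\delta_j^{1/4}\le\delta_k^{1/8}.\tag{9}$$

By Borel–Cantelli, almost every $\theta$ belongs to only finitely many of these sets. After removing a null set from $\mathcal G$, we also have $\gamma_\Lambda>0$ for all boxes and almost every $\theta$.

For large $\ell=|x-y|$, choose $k$ with $2b_k\le\ell<2b_{k+1}$. Iterate (7) for $\sup_\tau G_\Lambda$, starting at $x$, until the distance from $x$ exceeds $\ell/2$. The radii are at most $\ell/4$, so no box used contains $y$. A step of length $r+1$ gains a factor $\frac12t^{(r+1)/4}$. Hence

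$$\sup_\tau G_\Lambda(x,y;\tau)\le Ct^{\ell/8}.\tag{10}$$

For the average over $\theta$, translate $x$ to the origin. The exceptional set (9) adds at most $C\delta_k^{1/8}$, which is eventually smaller than any inverse power of $b_{k+1}$, and hence of $\ell$. ∎

## Superfluid fraction

*Proof of (ii).* The cylinder of side $L$ has at most $CL^d$ relevant addition energies. Integration over $\mu$ and Borel–Cantelli give $\gamma\ge L^{-d-2}$ for all large $L$ and almost every $(\omega,\theta)$. We remove the corresponding null set from $\mathcal G$.

A gauge transformation lets us divide the twist arbitrarily between two planes of bonds, near $x_1=L/3$ and $x_1=2L/3$. The energy depends only on the sum of the two phases, so its second derivative equals the mixed derivative. If $J_1,J_2$ are the currents through the two planes, second-order perturbation theory gives

$$\partial_\vartheta^2E_N=-\int_{-\infty}^\infty\langle T\,J_1(\tau)J_2(0)\rangle\,d\tau .$$

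Apply Lemma 1(c) to each term. The disconnected parts cancel because $\langle a_u^\dagger a_v\rangle=\langle a_v^\dagger a_u\rangle$. Thus

$$|\partial_\vartheta^2E_N|\le CL^{2d-2}\max\Big[\sup_\tau G(v,u';\tau)\,\chi(v',u)\Big],$$

where $u,v$ lie at the first plane and $u',v'$ at the second.

By (4), $\chi\le CL^{d+2}$. The iteration leading to (10), run with $\ell=L/4$, stays away from the closing bonds and from the second plane. It gives $\sup_\tau G\le Ct^{L/32}$, which proves (ii). ∎

## Compressibility

It remains to show that hybridization at successive scales does not destroy the density of addition energies.

Choose a coordinate $\theta_1$ on which $f$ depends and write $\theta=(\theta_1,\theta')$. Define

$$F_\Lambda(\theta',\mu)=\frac1{|\Lambda|}\int_0^1N_\Lambda\,d\theta_1,\qquad\nabla_hF=\frac{F(\mu+h)-F(\mu)}h .$$

We compare different increments $h$ in one box, and then different boxes at one increment.

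**Lemma 7.** *For $0<h'<h$, with $h$ small, and all $\varphi,\theta'$,*
$$\int_I\min\big(1,|\nabla_hF_\Lambda-\nabla_{h'}F_\Lambda|\big)\,d\mu\le C|\Lambda|^3h^{1/16}.$$

*Proof.* The function $|\Lambda|F_\Lambda$ is a sum of at most $C|\Lambda|$ terms $\operatorname{mes}\{\theta_1:g_N<\mu\}$. Each $E_N$ is smooth and periodic in $\theta_1$. Perturbation theory gives $|E_N'|\le CN$ and $E_N''\le CN$. Since $\int E_N''=0$, each $g=g_N$ satisfies $|g'|\le M$ and $\int|g''|\le M$, with $M=C|\Lambda|$.

Cut the circle into $\lceil h^{-1/2}\rceil$ equal arcs. Call an arc bad if $\int|g''|>h^{1/4}$ on it, or if $|g'|<h^{1/16}$ somewhere on it. There are at most $Mh^{-1/4}$ arcs of the first kind. On the other bad arcs $|g'|\le2h^{1/16}$. The $\mu$ within $h$ of the image of a bad arc, or of an endpoint of any arc, therefore have measure at most $CM^2h^{1/16}$.

For all other $\mu$, an arc either contributes nothing or maps monotonically over $[\mu,\mu+h]$. In the latter case its contributions to both quotients lie between the extreme values of $1/|g'|$ on the arc, which differ by at most $h^{1/8}$. The number of such arcs has integral over $\mu$ at most $M$. Summing over $N$ gives the result. ∎

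Let $\Lambda_0=\{0\}$ and $\ell_0=1$. For $k\ge1$, let $\Lambda_k$ be a cube whose side $\ell_k$ is a power of two in $[b_k^{d+2},2b_k^{d+2})$. Put $h_k=\delta_k^{1/4}$.

**Lemma 8.** *If a cube $\Lambda$ is tiled by translates $\Lambda_k+z$, then*
$$\frac1{|\Lambda|}\int_{\mathcal G}d\omega\int d\theta\,\Big|\nabla_{h_k}\Big(N_\Lambda-\sum_zN_{\Lambda_k+z}\Big)\Big|\le\epsilon_k:=C\big(b_k^{d+1}/\ell_k+\delta_k^{1/8}\big).$$

*Proof.* For $k\ge1$ we have $h_k\le\delta_{k-1}$. Hence, for every $k$, Lemma 6 applies at both $\mu$ and $\mu+h_k$.

If $x$ is $k$-regular, (6) shows that intersecting any box containing $x$ with $Q_{b_k}(x)$ changes $\langle n_x\rangle$ by at most $C\delta_k^{1/2}$. The set of $(\omega,\theta)$ where $x$ fails to be $k$-regular at either chemical potential has measure at most $C(b_k+1)^d\delta_k^{1/2}$. After division by $h_k$, both errors are at most $C\delta_k^{1/8}$ per site.

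The truncated densities for $\Lambda$ and for the tile of $x$ coincide unless $Q_{b_k}(x)$ leaves that tile. This happens for a fraction at most $Cb_k/\ell_k$ of the sites. At such a site each truncated density is a step function of $\mu$ with at most $Cb_k^d$ bounded jumps. Its difference quotient has $L^1$ norm at most $Cb_k^d$. ∎

*Proof of (iii).* For almost every $\theta'$, the function $f(\cdot,\theta')$ is analytic and non-constant. So $F_{\Lambda_0}$ is absolutely continuous in $\mu$, and $\int\partial_\mu F_{\Lambda_0}\,d\theta'=\kappa_0$.

Fix a cutoff $\Theta\ge1$ and let $w=\min(\Theta,\partial_\mu F_{\Lambda_0})$. Let $w_\Lambda$ be the average of $w(\theta'+(\alpha x)',\mu)$ over $x\in\Lambda$, and define the deficit

$$\Delta(\Lambda,h)=\int_{\mathcal G}d\omega\int d\theta'\,(w_\Lambda-\nabla_hF_\Lambda)_+ .$$

By dominated convergence, $\Delta(\Lambda_0,h_0)\to0$ as $t\to0$.

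Lemma 8, translation covariance and convexity of the positive part give

$$\Delta(\Lambda,h_k)\le\Delta(\Lambda_k,h_k)+\epsilon_k\tag{11}$$

for every cube tiled by $\Lambda_k$. The integrand of $\Delta$ is at most $\Theta$, because $F_\Lambda$ is non-decreasing in $\mu$. Lemma 7 therefore yields

$$\Delta(\Lambda_{k+1},h_{k+1})\le\Delta(\Lambda_k,h_k)+\epsilon_k+C\Theta|\Lambda_{k+1}|^3h_k^{1/16}.$$

By (8), the errors are summable in $k$ and their sum tends to zero with $t$. Hence $\sup_k\Delta(\Lambda_k,h_k)\to0$.

In (11), move the $\theta'$ integral inside the positive part by Jensen's inequality. Let $\Lambda$ grow, and then let $k\to\infty$. Since $\rho$ is monotone, $\nabla_{h_k}\rho\to\kappa$ almost everywhere. Bounded convergence gives

$$\int_{\mathcal G}\Big(\int w\,d\theta'-\kappa\Big)_+d\omega\le\sup_k\Delta(\Lambda_k,h_k)\longrightarrow0\qquad(t\to0).$$

The complement of $\mathcal G$ contributes at most $\Theta t^c$. As $\Theta\to\infty$, $\int w\,d\theta'$ increases to $\kappa_0$ in $L^1$. This proves the first assertion.

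If $\kappa(\mu)>0$, then $\rho(\mu+h)>\rho(\mu-h)$ for every $h>0$. The number of addition energies in $[\mu-h,\mu+h)$ is $N_\Lambda(\mu+h)-N_\Lambda(\mu-h)$, so it grows in proportion to $|\Lambda|$. In particular, the gap closes. ∎

## Conclusions

The gapless insulator suggested by the numerical work of [6] exists in the lattice version of the five-beam quasicrystal, in the thermodynamic limit and without any approximation to the ground state. It occurs for every on-site repulsion once the hopping is small enough, and its compressibility is asymptotically at least the atomic value. The same conclusion holds in every dimension for every non-constant analytic quasiperiodic potential.

The theorem concerns the lattice model (2), and it does not locate the transition to the superfluid. It covers most beam configurations in any fixed small neighbourhood of the regular pentagon, but it does not decide whether the exact pentagon belongs to $\mathcal G$. Special quasiperiodic geometries can support states extended along lines [22], so that case and the continuum gas need further ideas.

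## References

1. D. Shechtman, I. Blech, D. Gratias and J. W. Cahn, Phys. Rev. Lett. **53**, 1951 (1984).
2. L. Guidoni, C. Triché, P. Verkerk and G. Grynberg, Phys. Rev. Lett. **79**, 3363 (1997).
3. A. O. Neely *et al.*, arXiv:2604.07631.
4. T. Giamarchi and H. J. Schulz, Phys. Rev. B **37**, 325 (1988).
5. M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).
6. A. Cetoli and E. Lundh, *Towards a Bose glass transition in an optical Penrose quasicrystal*, arXiv preprint (2011).
7. C. Zhang, A. Safavi-Naini and B. Capogrosso-Sansone, Phys. Rev. A **91**, 031604 (2015).
8. R. Gautier, H. Yao and L. Sanchez-Palencia, Phys. Rev. Lett. **126**, 110401 (2021).
9. Z. Zhu, H. Yao and L. Sanchez-Palencia, Phys. Rev. Lett. **130**, 220402 (2023).
10. J.-C. Yu, S. Bhave, L. Reeve, B. Song and U. Schneider, Nature **633**, 338 (2024).
11. Z. Ou *et al.*, arXiv:2612.33407.
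12. J. Bourgain, M. Goldstein and W. Schlag, Acta Math. **188**, 41 (2002).
13. J. Bourgain, Geom. Funct. Anal. **17**, 682 (2007).
14. S. Jitomirskaya, W. Liu and Y. Shi, Geom. Funct. Anal. **30**, 457 (2020).
15. V. Mastropietro, Phys. Rev. Lett. **115**, 180401 (2015).
16. J. Fröhlich and T. Spencer, Commun. Math. Phys. **88**, 151 (1983).
17. B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, *ibid.* **77**, 127 (1980).
18. L. Heeney, M. Lis, K. Ryan and D. Ueltschi, arXiv:2612.37706.
19. R. B. Griffiths, J. Math. Phys. **10**, 1559 (1969).
20. S. Basu, R. Pollack and M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed. (Springer, 2006), Ch. 14.
21. R. Wongkew, Pacific J. Math. **159**, 177 (1993).
22. A. Szabó and U. Schneider, Phys. Rev. B **101**, 014205 (2020).
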